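\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\AC}{\operatorname{AC}}

\begin{document}

\title[The Orbit Method up to Bounded Error]{The Orbit Method for Homogeneous Spaces up to Bounded Error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E46, 22E45, 43A85}
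\keywords{Plancherel Measure, Homogeneous Space, Momentum Map, Orbit Method, Localized Vector, Discrete Series}

\begin{abstract}
Let $X$ be any homogeneous space for a real reductive algebraic group $G$. We show that the semisimple coadjoint orbit attached to each representation in the support of $L^2(X)$ lies within a bounded distance, depending only on $G$, of the closure of the image of the momentum map. When $X$ is algebraic, the converse holds as well, so the two sets of semisimple orbits are at finite Hausdorff distance. For every $X$ their asymptotic cones agree. Earlier results were asymptotic and excluded the most singular directions. Our estimates are uniform up to the walls, include non-tempered representations, and extend to vector bundles. They follow from a description of Langlands parameters in terms of approximate eigenvectors of the Lie algebra.
\end{abstract}

\maketitle

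\section{Introduction}

Let $G$ be a real reductive algebraic group, by which we mean an open subgroup of the real points of a connected reductive algebraic group over $\R$. Let $\g$ be its Lie algebra. The orbit method proposes to describe the unitary dual $\widehat G$, at least approximately, by coadjoint orbits in $i\g^*$.

Suppose $G$ acts transitively on a manifold $X$. Write $L^2(X)$ for the space of square integrable half densities, and $\supp L^2(X)\subset\widehat G$ for the support of its Plancherel measure. If $G_x$ is the stabilizer of $x\in X$ and $\g_x$ is its Lie algebra, then the inclusions $iT_x^*X=i(\g/\g_x)^*\subset i\g^*$ define the \emph{momentum map}
\[\mu\colon iT^*X\longrightarrow i\g^*.\]
The orbit method suggests that a representation belongs to $\supp L^2(X)$ exactly when its orbit lies in the image of $\mu$. For reductive groups this is not literally true, and one would like to know the size of the error.

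Harris and Weich \cite[Theorem 1.1]{HW17}, building on \cite{HHO16} and \cite{Ha18}, proved that the error disappears at infinity in regular directions. If $X$ has an invariant density, then
\begin{equation}\label{eq:HW}
\AC\Bigl(\bigcup_{\sigma\in\supp L^2(X)\cap\widehat G'_{\rm temp}}\mathcal O_\sigma\Bigr)\cap(i\g^*)'=\overline{\mu(iT^*X)}\cap(i\g^*)'.
\end{equation}
Here $\widehat G'_{\rm temp}$ consists of the tempered representations with regular infinitesimal character, $\mathcal O_\sigma$ is the orbit of Rossmann and Duflo, and $(i\g^*)'$ is the regular semisimple set. The \emph{asymptotic cone} $\AC(S)$ consists of $0$ and all limits of sequences $t_n\xi_n$ with $\xi_n\in S$ and $t_n\downarrow0$.

The strongest general result that we know is due to Harris and Oshima \cite[Theorem 1.4]{HO24}. They assume that $X$ has an invariant density and that $\g_x$ is algebraic. They obtain an analogue of \eqref{eq:HW} in which $(i\g^*)'$ is replaced by the set of semisimple elements whose centralizer has the same type as that of a generic point of $\mu(iT^*X)$. Both theorems allow an error $o(|\lambda|)$ at a parameter $\lambda$, and both omit the directions which are more singular than the generic one. We will show that the error is \emph{bounded}, in all semisimple directions and on the whole unitary dual.
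\bigskip

To measure the error, fix a Cartan involution $\theta$, with maximal compact subgroup $K$ and decomposition $\g=\mf k\oplus\mf p$. Fix an invariant bilinear form $B$ for which $|Y|^2=-B(Y,\theta\overline Y)$ is a Hermitian norm on $\g_\C$, scaled so that $|[Y,Z]|\le|Y||Z|$. We identify $\g_\C^*$ with $\g_\C$ by $\xi(Y)=B(\xi,Y)$, and we write $g\xi$ for $\op{Ad}(g)\xi$. An element $\lambda\in i\g^*$ is \emph{normal} if $[\lambda,\theta\lambda]=0$, or equivalently if $\lambda\in i\mf j$ for some $\theta$-stable Cartan subalgebra $\mf j$. Let $\mathcal M$ be the set of normal elements. Each semisimple $G$-orbit meets $\mathcal M$ in a single $K$-orbit \cite{RS90}, so distances in $\mathcal M$ serve as distances between real semisimple orbits.

The Langlands classification attaches to $\sigma\in\widehat G$ a $\theta$-stable cuspidal Levi subgroup $M_1A_1$, a discrete series representation $\delta$ of $M_1$ with Harish-Chandra parameter $\lambda_\delta$, and an element $\nu=\nu_r+\nu_i$ with $\nu_r\in\mf a_1^*$ and $\nu_i\in i\mf a_1^*$ (see Section \ref{sec:irreducible}). Put
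\[\lambda_\sigma=\lambda_\delta+\nu_i\in\mathcal M,\qquad\mathcal O_\sigma=G\lambda_\sigma.\]
The $K$-orbit of $\lambda_\sigma$ depends only on $\sigma$. On $\widehat G'_{\rm temp}$, the orbit $\mathcal O_\sigma$ is the one in \eqref{eq:HW}. For a unitary representation $\pi$ of $G$, let
\[\Sigma(\pi)=\bigcup_{\sigma\in\supp\pi}K\lambda_\sigma.\]
The spectral and geometric sets to be compared are
\[\Sigma(X)=\Sigma(L^2(X)),\qquad\mathcal C(X)=\overline{\mu(iT^*X)}\cap\mathcal M.\]

Finally, let $\epsilon(x)$ be the largest number $\epsilon\le1$ such that
\[Y\in\g,\quad|Y|<\epsilon,\quad\exp Y\in G_x\quad\Longrightarrow\quad Y\in\g_x.\]
It is positive because $G_x$ is closed. Put $\epsilon(X)=\inf_x\epsilon(x)$. We call $X$ \emph{algebraic} if $G_x$ has the same dimension as its Zariski closure. This holds whenever $G_x$ has finitely many components and $\g_x$ is algebraic.

\begin{theorem}\label{thm:main}
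Let $G$ be a real reductive algebraic group. There is a constant $C$, depending only on $G$ and $B$, such that the following holds for every homogeneous space $X$ for $G$.
\begin{enumerate}
\item[(a)] Every $\lambda\in\Sigma(X)$ satisfies $\dist(\lambda,\mathcal C(X))\le C$.
\item[(b)] If $\epsilon(X)>0$, then every $\lambda\in\mathcal C(X)$ satisfies $\dist(\lambda,\Sigma(X))\le C/\epsilon(X)$.
\item[(c)] $\AC(\Sigma(X))=\mathcal C(X)$.
\end{enumerate}
If $X$ is algebraic, then $\epsilon(X)>0$, and so the Hausdorff distance between $\Sigma(X)$ and $\mathcal C(X)$ is finite.
\end{theorem}

Parts (a) and (c) require no invariant density and no hypothesis on the stabilizer. The theorem compares real orbits, so it distinguishes, for instance, between discrete series with the same infinitesimal character. The bounds have the correct order of magnitude; see Section \ref{sec:sharp}. Passing to asymptotic cones, we can replace $(i\g^*)'$ in \eqref{eq:HW} by the set $(i\g^*)_{\rm ss}$ of all semisimple elements.

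\begin{corollary}\label{cor:cone}
For every homogeneous space $X$ for $G$,
\[\AC\Bigl(\bigcup_{\sigma\in\supp L^2(X)}\mathcal O_\sigma\Bigr)\cap(i\g^*)_{\rm ss}=\overline{\mu(iT^*X)}\cap(i\g^*)_{\rm ss}.\]
Moreover, \eqref{eq:HW} holds for every $X$.
\end{corollary}

Here is an application which needs the bounded error. Results on asymptotic cones can produce infinitely many discrete series in $L^2(X)$. They cannot rule out a sequence of discrete series whose distance from the walls grows more slowly than their norm, a difficulty pointed out in \cite[Section 7]{HW17}. Theorem \ref{thm:main} gives an equivalence.

\begin{corollary}\label{cor:ds}
Suppose $G$ has a compact Cartan subgroup with Lie algebra $\mf t\subset\mf k$, and let $\mathcal W\subset i\mf t^*$ be an open Weyl chamber for the roots of $\mf t$ in $\g_\C$. There is a constant $C'$, independent of $X$, for which the following are equivalent.
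\begin{enumerate}
\item[(i)] The image of $\mu$ meets $\mathcal W$.
\item[(ii)] $L^2(X)$ contains one Harish-Chandra discrete series representation whose parameter lies in $\mathcal W$ at distance more than $C'$ from the walls.
\item[(iii)] $L^2(X)$ contains Harish-Chandra discrete series representations whose parameters lie in $\mathcal W$ arbitrarily far from the walls.
\end{enumerate}
\end{corollary}

The new implication is (ii)$\Rightarrow$(i). For spaces with an invariant density, (i)$\Rightarrow$(iii) follows from \cite{HW17}.

Theorem \ref{thm:bundle} extends parts (a) and (b) of Theorem \ref{thm:main} to equivariant Hermitian vector bundles of finite rank, with a twisted momentum map. It does not need the assumption, made in \cite{HW17}, that semisimple elements are dense in $\g_x$, and it accounts for the Whittaker counterexamples given there.

We should say what is not proved. When $\epsilon(X)=0$ we obtain a version of (b) whose constant depends on the point of $X$, and we do not know whether a uniform bound holds. The parameter $\lambda_\sigma$ is semisimple, so we say nothing about the non-semisimple part of a wave front set. Also, Harris and Oshima prove an exact algebraic constraint on the infinitesimal characters in $\supp L^2(X)$, and use it to identify most of the representations that occur \cite[Theorem 1.5]{HO24}. That result is complementary to ours, as are the criteria for temperedness and square integrability in \cite{BK15} and \cite{MO26}.

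\section{Localized Vectors in Unitary Representations}\label{sec:localized}

The results above follow from two theorems about approximate eigenvectors of $\g$. They take the place of the wave front set calculations in \cite{HW17} and \cite{HO24}. From now on, $C$ and $c$ denote positive constants which depend only on $G$ and $B$ and may change from line to line. A subscript indicates further dependence.

Let $\lambda\in\mathcal M$. The adjoint of $\ad\lambda$ on $\g_\C$ is $\ad\theta\lambda$, so $\ad\lambda$ is a normal operator. Write $Y=\sum_zY_z$ for the decomposition of $Y\in\g_\C$ according to its eigenvalues $z$. Put $a_z=1+|z|$ and
\[|Y|_\lambda=\Bigl(\sum_za_z|Y_z|^2\Bigr)^{1/2},\qquad|\eta|^*_\lambda=\Bigl(\sum_za_z^{-1}|\eta_z|^2\Bigr)^{1/2}.\]
A unit ball for $|\cdot|_\lambda^*$ has width $(1+|\alpha(\lambda)|)^{1/2}$ in the direction of a root $\alpha$, and width $1$ along the centralizer of $\lambda$.

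\begin{definition}
Let $\tau$ be a unitary representation of a closed subgroup $S\subset G$. Let $\lambda\in\mathcal M$ and $0<\hbar\le1$, and let $\{Y_j\}$ be a basis of $\mf s$ which is orthonormal for $|\cdot|_\lambda$. The \emph{defect} of $\tau$ at $\lambda$ is
\[\ell_\hbar(\tau,\lambda)=\inf_u\Bigl(\sum_j\|(\hbar\,d\tau(Y_j)-\lambda(Y_j))u\|^2\Bigr)^{1/2},\]
where $u$ runs over the smooth unit vectors of $\tau$.
\end{definition}

The expression under the infimum is the Hilbert--Schmidt norm of the map $Y\mapsto(\hbar\,d\tau(Y)-\lambda(Y))u$. It may therefore be computed in any orthonormal basis of $\mf s_\C$, and it agrees with the operator norm up to a factor $(\dim\g)^{1/2}$. The defect cannot increase under restriction to a subgroup, and it is unchanged when $S$, $\tau$ and $\lambda$ are all conjugated by an element of $K$.

We first estimate the defect of an induced representation. For $x=gS\in G/S$, let $\tau_x$ be the representation $s\mapsto\tau(g^{-1}sg)$ of $G_x$. Its class depends only on $x$.

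\begin{theorem}\label{thm:induced}
Let $\tau$ be a unitary representation of a closed subgroup $S\subset G$, and let $\pi=\Ind_S^G\tau$. For all $\lambda\in\mathcal M$ and $0<\hbar\le1$,
\[\inf_{x\in G/S}\ell_\hbar(\tau_x,\lambda)\ \le\ \ell_\hbar(\pi,\lambda)\ \le\ C\inf_{x\in G/S}\Bigl(\ell_\hbar(\tau_x,\lambda)+1+\frac{\hbar}{\epsilon(x)}\Bigr).\]
\end{theorem}

Next, the points where an irreducible representation has bounded defect determine its parameter up to bounded error.

\begin{theorem}\label{thm:irreducible}
Let $\sigma\in\widehat G$.
\begin{enumerate}
\item[(a)] $\ell_1(\sigma,\lambda_\sigma)\le C$.
\item[(b)] If $\lambda\in\mathcal M$, $0<\hbar\le1$ and $\ell_\hbar(\sigma,\lambda)\le R$, then $\dist(\lambda,\hbar K\lambda_\sigma)\le C_R$.
\end{enumerate}
\end{theorem}

The use of approximate eigenvectors to make the orbit method quantitative is due to Nelson and Venkatesh \cite{NV21}. If all the $|\alpha(\lambda)|$ are comparable to $T=|\lambda|$, our balls are the coin-shaped regions of P. Nelson \cite[Section 1]{Ne23}, with widths $T^{1/2}$ and $1$ in place of his $T^{1/2+\varepsilon}$ and $T^\varepsilon$. What we need here is a separate scale for each root, no loss of $T^\varepsilon$, and uniformity over all of $\widehat G$. The first inequality of Theorem \ref{thm:induced} adapts the central idea of \cite{HW17}, which is to differentiate at $x$ only along $\g_x$.

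We prove Theorem \ref{thm:induced} in Section \ref{sec:induced}. Section \ref{sec:perturb} shows that a ball of bounded radius for $|\cdot|^*_\lambda$ meets only orbits close to that of $\lambda$. Section \ref{sec:infchar} deduces the corresponding statement for infinitesimal characters, and Section \ref{sec:irreducible} proves Theorem \ref{thm:irreducible}. The results of the introduction are derived in Section \ref{sec:applications}. The last section discusses sharpness and Whittaker models.

\section{Proof of Theorem \ref{thm:induced}}\label{sec:induced}

We begin with two elementary lemmas. The first says that $\g$ has bounded structure constants for $|\cdot|_\lambda$, and that $\lambda$ is a character up to bounded error.

\begin{lemma}\label{lem:norm}
Let $\lambda\in\mathcal M$. The norms $|\cdot|_\lambda$ and $|\cdot|_\lambda^*$ are invariant under complex conjugation and dual under $B$, and $|\cdot|^*_\lambda\le|\cdot|\le|\cdot|_\lambda$. Moreover,
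\begin{gather}
|[Y,Z]|_\lambda\le C|Y|_\lambda|Z|_\lambda,\qquad|[Y,\eta]|^*_\lambda\le C|Y|_\lambda|\eta|^*_\lambda,\label{eq:bracket}\\
|[Y,\lambda]|^*_\lambda\le|Y|_\lambda,\qquad|\lambda([Y,Z])|\le|Y|_\lambda|Z|_\lambda.\label{eq:character}
\end{gather}
If $\lambda,\lambda'\in i\mf j$ for a $\theta$-stable Cartan subalgebra $\mf j$ and $|\lambda-\lambda'|\le r$, then $|\cdot|_\lambda$ and $|\cdot|_{\lambda'}$ agree up to a factor $(1+r)^{1/2}$. In particular, $\ell_\hbar(\tau,\lambda')\le C_r(1+\ell_\hbar(\tau,\lambda))$.
\end{lemma}

\begin{proof}
Conjugation carries the $z$-eigenspace to the $(-\bar z)$-eigenspace, and $B$ pairs it with the $(-z)$-eigenspace. The bracket adds eigenvalues, $a_{z+z'}\le a_za_{z'}$, and there are at most $\dim\g$ eigenvalues. This gives the first inequality of \eqref{eq:bracket}, and the second is its dual. The first inequality of \eqref{eq:character} follows from $|z|\le a_z$, and implies the second. For the last assertion, both norms are diagonal in the root decomposition, and $|\alpha(\lambda-\lambda')|\le r$ for each root $\alpha$.
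\end{proof}

\begin{lemma}\label{lem:support}
Let $\pi$ be a unitary representation of $G$. The infimum defining $\ell_\hbar(\pi,\lambda)$ may be taken over unit vectors of the form $\pi(\varphi)v$ with $\varphi\in C_c^\infty(G)$. The set $\{\sigma\in\widehat G\mid\ell_\hbar(\sigma,\lambda)<R\}$ is open for each $R$, and
\[\ell_\hbar(\pi,\lambda)=\inf_{\sigma\in\supp\pi}\ell_\hbar(\sigma,\lambda).\]
\end{lemma}

\begin{proof}
If $v$ is smooth and $\varphi$ runs through an approximate identity, then $\pi(\varphi)v\to v$ together with all derivatives. This proves the first claim. Given $\varphi$, there are $\varphi_j\in C_c^\infty(G)$ such that $\pi(\varphi_j)=(\hbar\,d\pi(Y_j)-\lambda(Y_j))\pi(\varphi)$ in every representation. Let $F_\varphi\in C^*(G)$ be the negative part of the self-adjoint element
\[\sum_j\varphi_j^**\varphi_j-R^2\varphi^**\varphi.\]
By the first claim, $\ell_\hbar(\pi,\lambda)<R$ if and only if $\pi(F_\varphi)\ne0$ for some $\varphi$. The condition $\sigma(F_\varphi)\neq0$ is open in $\widehat G$, and the kernel of $\pi$ in $C^*(G)$ is the intersection of the kernels of the members of $\supp\pi$ \cite[Chapters 3 and 8]{Di77}. The other claims follow.
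\end{proof}

Realize $\pi=\Ind_S^G\tau$ on functions $f$ on $G$ with values in the space of $\tau$ such that
\[f(gs)=m(s)\tau(s)^{-1}f(g),\qquad m(s)=|\det\op{Ad}(s)_{\g/\mf s}|^{1/2}.\]
Then $\|f(g)\|^2$ is a density on $G/S$, and its integral is $\|f\|^2$.

\subsection*{The first inequality}
By Lemma \ref{lem:support} it suffices to consider $f=\pi(\varphi)v$. This is a smooth function on $G$, and its values are smooth vectors of $\tau$. If $x=gS$ and $Y\in\g_x$, then
\[\bigl((\hbar\,d\pi(Y)-\lambda(Y))f\bigr)(g)=(\hbar\,d\tau_x(Y)-\lambda(Y))f(g)-\hbar\,dm(g^{-1}Y)f(g).\]
The first operator on the right is skew-symmetric and the second is a real scalar. Omitting the second term therefore does not increase the norm. For an orthonormal basis $\{Y_j\}$ of $(\g,|\cdot|_\lambda)$, the sum
\[\sum_j\bigl\|\bigl((\hbar\,d\pi(Y_j)-\lambda(Y_j))f\bigr)(g)\bigr\|^2\]
is independent of the basis. Choosing a basis which extends one of $\g_x$, we see that the sum is at least $\ell_\hbar(\tau_x,\lambda)^2\|f(g)\|^2$. Now integrate over $G/S$.

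\subsection*{The second inequality}
Fix $x$. Since $\pi\cong\Ind_{G_x}^G\tau_x$, we may assume $S=G_x$. Let $\mf v$ be the orthogonal complement of $\mf s$ for $|\cdot|_\lambda$. Put $r=c\,\epsilon(x)$ with $c$ small, and
\[\mathcal B=\{Z\in\mf v\mid|Z|_\lambda<r\}.\]

We claim that $Z\mapsto\exp(Z)S$ is injective on $\mathcal B$. For $Z,Z'\in\mathcal B$, each term of degree at least two in the Campbell--Hausdorff series of $\exp(-Z')\exp Z$ is an iterated bracket applied to $[Z',Z]=[Z',Z-Z']$. So \eqref{eq:bracket} gives
\[\exp(-Z')\exp Z=\exp(Z-Z'+E),\qquad|E|_\lambda\le Cr|Z-Z'|_\lambda.\]
If this element lies in $S$, then $Z-Z'+E\in\mf s$ by the definition of $\epsilon(x)$. As $Z-Z'$ is orthogonal to $\mf s$, we get $|Z-Z'|_\lambda\le|E|_\lambda$, which forces $Z=Z'$.

The left-trivialized differential of $\exp$ at $Z\in\mathcal B$ is $J_Z=(1-e^{-\ad Z})/\ad Z$, which is within $Cr$ of the identity in the operator norm of $|\cdot|_\lambda$. Hence $\mathcal B$ is a chart for $G/S$. In this chart, $\|f\|^2$ is the integral of $\|f(\exp Z)\|^2$ against a Lebesgue measure on $\mf v$ times a Jacobian between $1/2$ and $2$.

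Choose $\phi\in C_c^\infty(\mathcal B)$ with $0\le\phi\le1$, equal to $1$ on $\frac12\mathcal B$, and with $|d\phi(Z')|\le C|Z'|_\lambda/r$ at every point. Let $u$ be a smooth unit vector of $\tau$ whose defect is at most $R:=\ell_\hbar(\tau,\lambda)+1$. Define a smooth vector $f$ of $\pi$, supported in the chart, by
\[f(\exp Z)=\phi(Z)e^{-\lambda(Z)/\hbar}u.\]
Then $\|f\|^2\ge c\op{vol}(\mathcal B)$.

Let $Y\in\g$ with $|Y|_\lambda=1$, and let $Z\in\mathcal B$. For small $t$, write $\exp(-tY)\exp Z=\exp Z_t\exp U_t$ with $Z_t\in\mf v$ and $U_t\in\mf s$. The derivatives at $t=0$ satisfy
\[-e^{-\ad Z}Y=J_Z\dot Z+\dot U.\]
Thus $|\dot Z|_\lambda+|\dot U|_\lambda\le C$, and
\[Y+\dot Z+\dot U=(1-e^{-\ad Z})Y+(1-J_Z)\dot Z=[Z,Y']\]
with $|Y'|_\lambda\le C$. By \eqref{eq:character}, $|\lambda(Y+\dot Z+\dot U)|\le C$. Also $|dm(\dot U)|\le C|\dot U|\le C$, because $dm(\dot U)$ is half the trace of $\ad\dot U$ on $\g/\mf s$. The value of $(\hbar\,d\pi(Y)-\lambda(Y))f$ at $\exp Z$ is $e^{-\lambda(Z)/\hbar}$ times
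\[\hbar\,d\phi(\dot Z)u+\phi(Z)\bigl(\hbar\,dm(\dot U)-\lambda(Y+\dot Z+\dot U)\bigr)u-\phi(Z)\bigl(\hbar\,d\tau(\dot U)-\lambda(\dot U)\bigr)u.\]
This vector has norm at most $C(\hbar/r+R)$. Integrating over $\mathcal B$ gives
\[\|(\hbar\,d\pi(Y)-\lambda(Y))f\|\le C(\hbar/r+R)\|f\|,\]
and Theorem \ref{thm:induced} is proved. \qed

\section{Perturbations of Normal Elements}\label{sec:perturb}

A perturbation $\eta$ with $|\eta|^*_\lambda\le R$ may be as large as $|\lambda|^{1/2}$. We show that it can nevertheless be conjugated to a bounded one. The method is block diagonalization by a fixed point argument, as in the perturbation theory of matrices.

\begin{lemma}\label{lem:straighten}
Let $\mf j$ be a $\theta$-stable Cartan subalgebra, let $\lambda\in i\mf j$, and let $\xi\in i\g$ satisfy $|\xi-\lambda|^*_\lambda\le R$. Then there are $\lambda_0\in i\mf j$, $Z\in\g$ and $\zeta\in i\g$ such that
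\[\xi=e^{\ad Z}(\lambda_0+\zeta),\qquad[\lambda_0,\zeta]=0,\qquad|\lambda-\lambda_0|+|Z|_{\lambda_0}+|\zeta|\le C_R,\]
and such that $|\zeta|<|z|$ for every nonzero eigenvalue $z$ of $\ad\lambda_0$.
\end{lemma}

\begin{proof}
We first find $D(R)\ge1$ with the following property: if all nonzero eigenvalues of $\ad\lambda$ have modulus at least $D=D(R)$, then the lemma holds with $\lambda_0=\lambda$.

Let $P$ be the orthogonal projection onto the sum of the nonzero eigenspaces, and put $\eta=\xi-\lambda$. For $Z\in P\g$ with $|Z|_\lambda\le4R$, we have
\begin{equation}\label{eq:expand}
e^{-\ad Z}\xi-\lambda=\eta+[\lambda,Z]+[Z,\omega(Z)],
\end{equation}
where
\[\omega(Z)=-\eta+\sum_{k\ge2}\frac{(-1)^k}{k!}(\ad Z)^{k-2}[Z,\xi].\]
By Lemma \ref{lem:norm}, both $\omega(Z)$ and the right side of \eqref{eq:expand} have $|\cdot|^*_\lambda$-norm at most some $F(R)$ which does not depend on $D$.

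If $|z|\ge D$ and $|z+z'|\ge D$, then $a_{z'}\le a_z+a_{z+z'}\le2D^{-1}a_za_{z+z'}$. Applying this to the components $[Z_z,\omega_{z'}]$ gives
\[|P[Z,\omega]|^*_\lambda\le CD^{-1/2}|Z|_\lambda|\omega|^*_\lambda.\]
Also $|(\ad\lambda)^{-1}P\eta'|_\lambda\le2|\eta'|^*_\lambda$ for every $\eta'$, since $D\ge1$. So the continuous map
\[T(Z)=-(\ad\lambda)^{-1}P\bigl(\eta+[Z,\omega(Z)]\bigr)\]
takes values in $P\g$ and satisfies $|T(Z)|_\lambda\le2R+CD^{-1/2}RF(R)$. Choose $D(R)>F(R)$ so large that this is at most $4R$. By Brouwer's theorem, $T$ has a fixed point $Z$. For this $Z$, the element $\zeta$ given by \eqref{eq:expand} satisfies $P\zeta=0$. Hence $[\lambda,\zeta]=0$ and $|\zeta|=|\zeta|^*_\lambda\le F(R)<D$.

Now suppose that some root satisfies $0<|\alpha(\lambda)|<D(R)$. Let $\lambda_1$ be the orthogonal projection of $\lambda$ onto the common kernel in $i\mf j$ of all roots with $|\alpha(\lambda)|<D(R)$. Up to $K$-conjugacy there are finitely many choices of $\mf j$ and of a set of roots, so $|\lambda-\lambda_1|\le CD(R)$. By Lemma \ref{lem:norm}, $|\xi-\lambda_1|^*_{\lambda_1}\le R_1$, where $R_1$ depends only on $R$. Strictly more roots vanish on $\lambda_1$ than on $\lambda$. Repeat the argument with $(\lambda_1,R_1)$. After at most $\dim\g$ steps we reach the case already treated.
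\end{proof}

\begin{corollary}\label{cor:perturb}
Keep the notation of Lemma \ref{lem:straighten}.
\begin{enumerate}
\item[(i)] The closure of $G\xi$ contains a normal element within distance $C_R$ of $\lambda$.
\item[(ii)] The semisimple part of $\xi$ is conjugate under $\op{Int}\g_\C$ to an element of $\mf j_\C$ within distance $C_R$ of $\lambda$.
\item[(iii)] If $\mf q\subset\g$ is a parabolic subalgebra with $\lambda_0+\zeta\in i\mf q$, then $\lambda_0\in i(\mf q\cap\theta\mf q)$.
\end{enumerate}
\end{corollary}

\begin{proof}
A normal operator has the same kernel as its adjoint. So $\lambda_0$ and $\theta\lambda_0$ have the same centralizer $\g_0\subset\g$, which is reductive and $\theta$-stable. Let $G_0\subset G$ be the corresponding connected subgroup.

(i) Let $\zeta'$ be a point of least norm in the closure of $G_0\zeta$. Differentiating the norm along $\g_0\cap\mf p$ shows that $\zeta'$ is normal. Then $\lambda_0+\zeta'$ is normal and lies in the closure of $G\xi$, and $|\zeta'|\le|\zeta|$.

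(ii) The semisimple part $\zeta_s$ is conjugate under the complexification of $G_0$ to an element of $\mf j_\C$. The root values of this element are eigenvalues of $\ad\zeta$, and its central component is that of $\zeta$. So its norm is at most $C|\zeta|$.

(iii) The semisimple part $\lambda_0+\zeta_s$ lies in $\mf q_\C$, and hence in a Cartan subalgebra $\mf j'$ of $\g_\C$ contained in $\mf q_\C$. The eigenvalues of $\ad\zeta_s$ have smaller modulus than the nonzero eigenvalues of $\ad\lambda_0$. So the centralizer of $\lambda_0+\zeta_s$ lies in $\g_{0,\C}$. Thus $\lambda_0$ and $\theta\lambda_0$ both commute with $\mf j'$, and both belong to $\mf j'\subset\mf q_\C$.
\end{proof}

Applying (i) with $R=1$ to $\lambda/|\xi-\lambda|$ and $\xi/|\xi-\lambda|$, we also obtain
\begin{equation}\label{eq:lipschitz}
\dist(\lambda,\overline{G\xi}\cap\mathcal M)\le C|\xi-\lambda|\qquad(\lambda\in\mathcal M,\ \xi\in i\g).
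\end{equation}

\section{Localization and the Infinitesimal Character}\label{sec:infchar}

\begin{proposition}\label{prop:infchar}
Let $\mf j$ be a $\theta$-stable Cartan subalgebra with complex Weyl group $W$, and let $\sigma\in\widehat G$ have infinitesimal character $\Lambda\in\mf j_\C$. If $\lambda\in i\mf j$ and $\ell_\hbar(\sigma,\lambda)\le R$, then $|\lambda-\hbar w\Lambda|\le C_R$ for some $w\in W$.
\end{proposition}

\begin{proof}
Put $A(Y)=\hbar\,d\sigma(Y)-\lambda(Y)$. Let $\{Y_j\}$ be an orthonormal basis of $(\g,|\cdot|_\lambda)$, and write $A_j=A(Y_j)$. Since
\[[A(Y),A(Z)]=\hbar A([Y,Z])+\hbar\lambda([Y,Z]),\]
Lemma \ref{lem:norm} shows that $[A_j,A_k]$ is a combination of $1$ and the $A_l$ with coefficients bounded by $C$.

\emph{Step 1: higher derivatives.} Let $\Delta=-\sum_jA_j^2$. The operator $\Delta+1$ is the Laplacian of the representation $(g,t)\mapsto e^{it}\sigma(g)$ of $G\times\R$, taken with respect to the basis consisting of $(0,1)$ and the $(\hbar Y_j,i\lambda(Y_j))$. By E. Nelson's theorems \cite{Ne59}, $\Delta$ is essentially self-adjoint on the smooth vectors, and a vector in the domain of every power of its closure is smooth. The bottom of the spectrum is $\ell_\hbar(\sigma,\lambda)^2$. Choose a unit vector $v$ in the spectral subspace of $[0,R^2+1]$. It is smooth, and $\|\Delta^kv\|\le(R^2+1)^k$.

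For a smooth vector $u$, let $N_k(u)^2=\sum_{|J|\le k}\|A_Ju\|^2$, where $A_J$ runs over the words in the $A_j$. The commutator $[\Delta,A_J]$ is a combination of words of length at most $|J|+1$, with bounded coefficients. Hence
\begin{align*}
N_{k+1}(u)^2&=\|u\|^2+\sum_{|J|\le k}\langle\Delta A_Ju,A_Ju\rangle\\
&\le N_k(u)^2+N_k(\Delta u)N_k(u)+C_kN_{k+1}(u)N_k(u).
\end{align*}
So $N_{k+1}(u)\le C_k(N_k(u)+N_k(\Delta u))$. By induction, $N_k(v)\le C_{k,R}$.

\emph{Step 2: invariant polynomials.} Let $p$ be a polynomial on $\g_\C^*$ which is invariant under $\op{Int}\g_\C$. Let $p(\partial)$ be the operator on $\g$ with $p(\partial)e^{\xi(Y)}=p(\xi)e^{\xi(Y)}$, and let
\[j(Y)=\det\frac{\sinh(\ad Y/2)}{\ad Y/2}.\]
The Duflo isomorphism \cite{Du77} is inverse to the Harish-Chandra isomorphism. That is, the distribution $f\mapsto p(\partial)[j^{1/2}\cdot(f\circ\exp)](0)$ is the central element of $U(\g_\C)$ which acts by $p(\Lambda)$ at infinitesimal character $\Lambda$. Apply this to the polynomial $p(\hbar\,\cdot)$ and the matrix coefficient of $v$. We get
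\[p(\hbar\Lambda)=\bigl(p(\lambda+\partial)\Phi\bigr)(0),\qquad\Phi(Y)=j^{1/2}(\hbar Y)\,e^{-\lambda(Y)}\langle\sigma(\exp\hbar Y)v,v\rangle.\]
By Step 1 and the inequality $|Y_j|\le1$, the derivatives of $\Phi$ at $0$ along the $Y_j$, up to order $|W|$, are bounded by $C_R$.

Suppose $\deg p\le|W|$. All norms on polynomials of bounded degree are equivalent. So the coefficients of $\eta\mapsto p(\lambda+\eta)$, in the coordinates $\eta(Y_j)$, are bounded by $C$ times its supremum on $\{\eta\in i\g\mid|\eta|^*_\lambda\le1\}$. Corollary \ref{cor:perturb}(ii) now gives a constant $C_1\ge1$, depending only on $G$ and $B$, such that
\begin{equation}\label{eq:poly}
|p(\hbar\Lambda)|\le C_R\sup\{|p(\lambda')|\mid\lambda'\in\mf j_\C,\ |\lambda'-\lambda|\le C_1\}.
\end{equation}

\emph{Step 3: the choice of $p$.} Put $r_w=|\hbar w\Lambda-\lambda|$. We may assume that $r_1$ is the least of these numbers and that $r_1\ge C_1$. There is a complex linear functional $h$ of norm one on $\mf j_\C$ with $|h(\hbar w\Lambda-\lambda)|\ge cr_w$ for all $w$. Indeed, for small $c$, each of these $|W|$ conditions fails on less than a fraction $1/|W|$ of the unit sphere. By Chevalley's restriction theorem,
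\[p(\lambda')=\prod_{w\in W}h(w\lambda'-\lambda)\]
extends to an invariant polynomial of degree at most $|W|$. If $|\lambda'-\lambda|\le C_1$, then the factor with $w=1$ has modulus at most $C_1$. The other factors have modulus at most
\[|w\lambda'-\lambda|\le|\lambda'-\hbar\Lambda|+r_w\le C_1+r_1+r_w\le3r_w.\]
Thus \eqref{eq:poly} gives $\prod_wr_w\le C_R\prod_{w\ne1}r_w$, and so $r_1\le C_R$.
\end{proof}

\section{Proof of Theorem \ref{thm:irreducible}}\label{sec:irreducible}

\subsection{Facts from the classification}
We use the following standard results. Constants for Levi subgroups of $G$ may be taken uniformly, since there are finitely many $K$-conjugacy classes of parabolic subgroups.

(F1) Each $\sigma\in\widehat G$ is a subquotient, containing a lowest $K$-type, of a representation $\Ind_{M_1A_1N_1}^G(\delta\otimes e^\nu)$, where $M_1A_1$ is $\theta$-stable and $\delta$ is in the discrete series of $M_1$. The data $(M_1A_1,\delta,\nu)$ are unique up to $K$-conjugacy. If $\mf t_1\subset\mf k$ is a Cartan subalgebra of $\mf m_1$ and $\lambda_\delta\in i\mf t_1$ is a Harish-Chandra parameter of $\delta$, then $\sigma$ has infinitesimal character $\lambda_\delta+\nu$. See \cite[Chapter 6]{Vo81}.

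(F2) There are a Cartan subalgebra $\mf t\supset\mf t_1$ of $\mf k$, a $\theta$-stable positive system for its centralizer $\mf t\oplus\mf a_0$, and a $\mf k$-highest weight vector of weight $\gamma$ in a lowest $K$-type of $\sigma$, such that
\[\gamma+2\rho_c-\rho=\lambda_\delta+\beta,\qquad B(\lambda_\delta,\beta)=0,\qquad|\beta|\le C.\]
Here $\rho$ and $\rho_c$ are the half sums of positive roots for $\g$ and $\mf k$. More precisely, $\beta=-\frac12\sum c_j\beta_j$, where $0\le c_j\le1$ and the $\beta_j$ are mutually orthogonal roots which are orthogonal to $\lambda_\delta$. See \cite[Proposition 5.3.3 and Chapter 6]{Vo81}.

(F3) Let $L$ be the centralizer of $\nu_i$, and let $Q=LN$ be a parabolic subgroup with Levi factor $L$. Then $\sigma\cong\Ind_Q^G\tau$, where $\tau$ is trivial on $N$ and $\tau|_L=\tau_0\otimes e^{\nu_i}$. Here $\tau_0$ is an irreducible unitary representation of $L$ with data $(M_1A_1,\delta,\nu_r)$. See \cite[Theorem 16.10]{Kn86}, \cite[Theorem 7.1]{ALTV20} and \cite{SV12}.

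(F4) Consider a discrete series representation of the identity component of $M_1$ with parameter $\lambda_\delta$. Under the maximal compact subgroup, each of its highest weights is the Blattner parameter plus a sum of roots of $\mf m_1$ which are positive on $\lambda_\delta$. The Blattner parameter is within distance $C$ of $\lambda_\delta$. See \cite[Theorem 9.20]{Kn86}.

\subsection{Real infinitesimal character}

\begin{proposition}\label{prop:real}
If $\nu_i=0$, then $|\nu|\le C$ and Theorem \ref{thm:irreducible} holds for $\sigma$.
\end{proposition}

\begin{proof}[Proof of (a) and of the bound on $\nu$]
We use the Casimir calculation which underlies Parthasarathy's Dirac inequality. Let $v$ be a unit vector as in (F2), let $\mf n_0$ be the sum of the positive root spaces, and put $\rho_n=\rho-\rho_c$. Choose an orthonormal basis $\{E\}$ of $\mf n_0$ consisting of $\mf t$-weight vectors, each lying in $\mf k_\C$ or $\mf p_\C$. Write $\alpha_E$ for the weight of $E$. The conjugates $\overline E$ form an orthonormal basis of the opposite nilradical, and $[E,\overline E]\in\mf t_\C$. Since $d\sigma(E)^*=-d\sigma(\overline E)$, we have
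\[\|Ev\|^2-\|\overline Ev\|^2=\gamma([E,\overline E])=\alpha_E(\gamma)B(E,\overline E).\]
Consequently,
\begin{equation}\label{eq:raising}
\begin{aligned}
Ev=0,\quad\|\overline Ev\|^2&=\alpha_E(\gamma)&&\text{if }E\in\mf k_\C,\\
\|Ev\|^2&=\|\overline Ev\|^2+\alpha_E(\gamma)&&\text{if }E\in\mf p_\C.
\end{aligned}
\end{equation}
With $Y$ running over an orthonormal basis of $\mf a_0$, put
\[\mathcal S=\sum_Y\|Yv\|^2+2\sum_{E\in\mf p_\C}\|\overline Ev\|^2.\]
By \eqref{eq:raising}, the sum of $\|Y'v\|^2$ over an orthonormal basis $\{Y'\}$ of $\mf p$ is $\mathcal S+2B(\gamma,\rho_n)$. It is also the difference of the Casimir eigenvalues of $\mf k$ and $\g$ on $v$, namely
\[\bigl(|\gamma+\rho_c|^2-|\rho_c|^2\bigr)-\bigl(|\lambda_\delta|^2+|\nu|^2-|\rho|^2\bigr).\]
Rearranging, and using $\gamma+\rho_c-\rho_n=\lambda_\delta+\beta$, we find
\[\mathcal S+|\nu|^2=|\gamma+\rho_c-\rho_n|^2-|\lambda_\delta|^2+4B(\rho_c,\rho_n)=|\beta|^2+4B(\rho_c,\rho_n)\le C.\]

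Thus $|\nu|\le C$ and $\mathcal S\le C$. Since $|\gamma-\lambda_\delta|\le C$, \eqref{eq:raising} gives
\[\|Ev\|^2+\|\overline Ev\|^2\le C(1+|\alpha_E(\lambda_\delta)|)=C|E|^2_{\lambda_\delta}.\]
The functional $\lambda_\delta$ vanishes on the $E$, on the $\overline E$, and on $\mf a_0$. On $\mf t$ it differs from the weight of $v$ by a bounded amount. Hence $\ell_1(\sigma,\lambda_\delta)\le C$.
\end{proof}

\begin{proof}[Proof of (b)]
Let $\lambda\in i\mf j$ with $\mf j$ a $\theta$-stable Cartan subalgebra. The infinitesimal character of $\sigma$ is represented in $i(\mf j\cap\mf k)+(\mf j\cap\mf p)$. By Proposition \ref{prop:infchar}, the component of $\lambda$ in $i\mf p$ has norm at most $C_R$. By Lemma \ref{lem:norm}, we may discard this component after enlarging $R$. So assume $\lambda\in i\mf k$.

The restriction of $|\cdot|_\lambda$ to $\mf k$ is then the norm attached to $\lambda$ by the identity component $K^0$. Apply Lemma \ref{lem:support} and Proposition \ref{prop:infchar} to $K^0$. We find that $\sigma$ contains a $K^0$-type with an extremal weight $\gamma'$ satisfying $|\hbar\gamma'-\lambda|\le C_R$. Let $V$ be a $K$-type of $\sigma$ which contains it. All $K^0$-constituents of $V$ are conjugate under $K$. So the eigenvalues on $V$ of any $Z\in i\mf k$ are at most $\max_{k\in K}B(k\gamma',Z)$.

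Take for $Z$ the sum of the roots of $\mf t_1+\mf a_1$ in $\g_\C$ which are positive on $\lambda_\delta$. Then $Z\in i\mf t_1$ and $|Z|\le C$, and each root has the same sign (positive, negative or zero) on $Z$ as on $\lambda_\delta$. By (F1) and Frobenius reciprocity, $V$ shares a $(K\cap M_1)$-type with $\delta$. By (F4), $Z$ has an eigenvalue on $V$ which is at least $B(\lambda_\delta,Z)-C$. Replace $\lambda$ by a $K$-conjugate which maximizes $B(\lambda,Z)$. Then
\begin{equation}\label{eq:convex}
B(\lambda,Z)\ge\hbar B(\lambda_\delta,Z)-C_R.
\end{equation}

At the maximum we have $[\lambda,Z]=0$. Since $Z$ and $\lambda_\delta$ have the same centralizer, there is a $\theta$-stable Cartan subalgebra $\mf j'$ such that $i\mf j'$ contains $\lambda$, $Z$ and $\lambda_\delta$. Conjugating within the complexification of this centralizer, we may represent the infinitesimal character of $\sigma$ as $\lambda_\delta+\nu'$ with $\nu'\in\mf j'_\C$ and $|\nu'|\le C$. Proposition \ref{prop:infchar} gives an element $w$ of the Weyl group of $\mf j'_\C$ with $|\lambda-\hbar w\lambda_\delta|\le C_R$. By \eqref{eq:convex},
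\[\hbar B(\lambda_\delta-w\lambda_\delta,Z)\le C_R.\]
It therefore suffices to prove that
\begin{equation}\label{eq:facet}
|\lambda_\delta-w\lambda_\delta|\le C\,B(\lambda_\delta-w\lambda_\delta,Z).
\end{equation}

Choose a positive system for $\mf j'_\C$ which makes $\lambda_\delta$ dominant, with fundamental weights $\varpi_k$. Modulo the center, $\lambda_\delta=\sum_{k\in I}b_k\varpi_k$ and $Z=\sum_{k\in I}n_k\varpi_k$ for one set $I$, with $b_k>0$ and integers $n_k\ge1$. We have $B(\varpi_k-w\varpi_k,\varpi_l)\ge0$ for all $k$ and $l$. For $l=k$,
\[B(\varpi_k-w\varpi_k,\varpi_k)=\tfrac12|\varpi_k-w\varpi_k|^2\ge c|\varpi_k-w\varpi_k|,\]
because only finitely many vectors occur. Multiplying by $b_k$ and summing over $I$ proves \eqref{eq:facet}.
\end{proof}

\subsection{The general case}
Write $\sigma=\Ind_Q^G\tau$ as in (F3). The element $\nu_i$ is central in $\mf l_\C$. So for normal $\lambda'\in i\mf l$ we have
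\begin{equation}\label{eq:twist}
\ell_\hbar(\tau|_L,\lambda')=\ell_\hbar(\tau_0,\lambda'-\hbar\nu_i),
\end{equation}
where the right side is computed for the group $L$.

For (a), Proposition \ref{prop:real} and \eqref{eq:twist} give $\ell_1(\tau|_L,\lambda_\sigma)\le C$. The spaces $\mf l_\C$ and $\mf n_\C$ are orthogonal and stable under $\ad\lambda_\sigma$, so they are orthogonal for $|\cdot|_{\lambda_\sigma}$. Both $d\tau$ and $\lambda_\sigma$ vanish on $\mf n$. Hence $\ell_1(\tau,\lambda_\sigma)\le C$. At the base point $x$ of $G/Q$ we have $\epsilon(x)\ge c$, and Theorem \ref{thm:induced} gives (a).

For (b), Theorem \ref{thm:induced} provides $x\in G/Q$ and a smooth unit vector $u$ with
\[\|(\hbar\,d\tau_x(Y)-\lambda(Y))u\|\le(R+1)|Y|_\lambda\qquad(Y\in\g_x).\]
Extend the functional $Y\mapsto\hbar\langle d\tau_x(Y)u,u\rangle$ on $\g_x$ to an element $\xi\in i\g$ with $|\xi-\lambda|^*_\lambda\le R+1$. It vanishes on the nilradical of the parabolic subalgebra $\g_x$, so $\xi\in i\g_x$.

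Write $\xi=g(\lambda_0+\zeta)$ with $g=\exp Z$ as in Lemma \ref{lem:straighten}, and put $y=g^{-1}x$. Then $\lambda_0+\zeta\in i\g_y$, and Corollary \ref{cor:perturb}(iii) gives $\lambda_0\in i(\g_y\cap\theta\g_y)$. For $Y\in\g_y$ we have $gY\in\g_x$, and Lemma \ref{lem:norm} gives $|gY|_\lambda\le C_R|Y|_{\lambda_0}$. Moreover,
\[|\lambda(gY)-\lambda_0(Y)|=|(\lambda-\xi)(gY)+\zeta(Y)|\le C_R|Y|_{\lambda_0}.\]
Since $\tau_y$ is equivalent to $s\mapsto\tau_x(gsg^{-1})$, it follows that $\ell_\hbar(\tau_y,\lambda_0)\le C_R$.

Write $y=kQ$ with $k\in K$. Then $\lambda'=k^{-1}\lambda_0$ is a normal element of $i\mf l$, and $\ell_\hbar(\tau|_L,\lambda')\le C_R$. By \eqref{eq:twist} and Proposition \ref{prop:real} for $L$, the point $\lambda'$ is within distance $C_R$ of $\hbar(K\cap L)(\lambda_\delta+\nu_i)$. As $|\lambda-\lambda_0|\le C_R$, this completes the proof of Theorem \ref{thm:irreducible}. \qed

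\section{Applications and Examples}\label{sec:applications}

We prove the estimates of Theorem \ref{thm:main} for vector bundles. Let $X=G/H$, and let $\tau$ be a finite dimensional unitary representation of $H$. For each irreducible constituent $V_k$ of $d\tau$, the normalized trace
\[\chi_k(Y)=\frac{\op{tr}(d\tau(Y)|V_k)}{\dim V_k}\]
is a character of $\mf h$. For $x=gH$, put
\[\mathcal Y_x=g\{\xi\in i\g^*\mid\xi|_{\mf h}=\chi_k\text{ for some }k\},\qquad\mathcal C(X,\tau)=\overline{\bigcup_{x\in X}\mathcal Y_x}\cap\mathcal M.\]
If $\tau$ is trivial, then $\mathcal Y_x=iT_x^*X$ and $\mathcal C(X,\tau)=\mathcal C(X)$.

\begin{theorem}\label{thm:bundle}
Let $H\subset G$ be any closed subgroup, let $\tau$ be as above, and let $\pi=\Ind_H^G\tau$. There is a constant $C_\tau$ such that:
\begin{enumerate}
\item[(a)] $\dist(\lambda,\mathcal C(X,\tau))\le C_\tau$ for all $\lambda\in\Sigma(\pi)$;
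\item[(b)] $\dist(\lambda,\Sigma(\pi))\le C_\tau(|\lambda-\xi|+\epsilon(x)^{-1})$ for all $\lambda\in\mathcal M$, $x\in X$ and $\xi\in\mathcal Y_x$.
\end{enumerate}
If $\dim\tau=1$, then $C_\tau$ may be chosen independently of $H$ and $\tau$.
\end{theorem}

\begin{proof}
We first claim that
\begin{equation}\label{eq:fiber}
\Bigl|\ell_\hbar(\tau_x,\lambda)-\min_{\xi\in\mathcal Y_x}|\hbar\xi-\lambda|^*_\lambda\Bigr|\le C_\tau,
\end{equation}
and that the left side is zero if $\dim\tau=1$. The compact Lie algebra $d\tau(\mf h)$ is the sum of its center and a compact semisimple ideal. Write $d\tau=\tau'+\tau''$ accordingly. Then $\tau'$ acts on $V_k$ by $\chi_k$. So the defect formed with $\tau'$ alone is exactly the minimum in \eqref{eq:fiber}. Next, $\tau''$ maps $\mf h$ homomorphically onto the semisimple ideal. If $x=gH$ and $Y\in\g_x$, the eigenvalues of $\ad\tau''(g^{-1}Y)$ on this ideal are therefore among those of $\ad Y$ on $\g$. On a compact semisimple Lie algebra, the spectral radius of $\ad$ is a norm. Hence $\|\tau''(g^{-1}Y)\|\le C_\tau|Y|$ uniformly in $x$. This proves \eqref{eq:fiber}.

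(a) Let $\sigma\in\supp\pi$ and $\lambda\in K\lambda_\sigma$. By Lemma \ref{lem:support} and Theorem \ref{thm:irreducible}(a),
\[\ell_1(\pi,\lambda)\le\ell_1(\sigma,\lambda)\le C.\]
By Theorem \ref{thm:induced} and \eqref{eq:fiber}, there are $x\in X$ and $\xi\in\mathcal Y_x$ with $|\xi-\lambda|^*_\lambda\le C_\tau$. The normal elements of $\overline{G\xi}$ lie in $\mathcal C(X,\tau)$, so Corollary \ref{cor:perturb}(i) gives (a).

(b) Put $\hbar=(|\lambda-\xi|+\epsilon(x)^{-1})^{-1}\le1$. Then $|\hbar\xi-\hbar\lambda|^*_{\hbar\lambda}\le1$ and $\hbar\le\epsilon(x)$. By \eqref{eq:fiber} and Theorem \ref{thm:induced}, $\ell_\hbar(\pi,\hbar\lambda)<R$, where $R$ depends only on the constant in \eqref{eq:fiber} and on $G$ and $B$. By Lemma \ref{lem:support}, the open set
\begin{equation}\label{eq:open}
\{\sigma\in\widehat G\mid\ell_\hbar(\sigma,\hbar\lambda)<R\}
\end{equation}
meets $\supp\pi$. By Theorem \ref{thm:irreducible}(b), each of its members satisfies $\dist(\lambda,K\lambda_\sigma)\le C_R/\hbar$.
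\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\tau$ to be trivial. Part (a) is Theorem \ref{thm:bundle}(a). Let $\lambda\in\mathcal C(X)$ and $\kappa>0$, and choose $x\in X$ and $\xi\in iT^*_xX$ with $|\lambda-\xi|\le\kappa$. Theorem \ref{thm:bundle}(b) gives
\[\dist(t\lambda,\Sigma(X))\le C\bigl(t\kappa+\epsilon(x)^{-1}\bigr)\qquad(t>0).\]
Taking $t=1$ and $\kappa\to0$ proves (b). Letting $t\to\infty$ first and then $\kappa\to0$ shows that $\dist(t\lambda,\Sigma(X))=o(t)$. Thus $\mathcal C(X)\subset\AC(\Sigma(X))$. The opposite inclusion follows from (a), since $\mathcal C(X)$ is a closed cone.

Suppose now that $X=G/H$ is algebraic. By Chevalley's theorem, the Zariski closure of $H$ is the stabilizer of a line in a finite dimensional algebraic representation $\varrho$. The stabilizer of this line in $\g$ is $\mf h$. Hence each $G_x$ preserves a line whose stabilizer in $\g$ is $\g_x$. Choose $\epsilon\in(0,1]$ so that $\|d\varrho(Y)\|<1$ whenever $|Y|<\epsilon$. For such $Y$, the operator $d\varrho(Y)$ is a polynomial in $\exp d\varrho(Y)$. If $\exp Y\in G_x$, then $d\varrho(Y)$ preserves the line, and $Y\in\g_x$. Thus $\epsilon(X)\ge\epsilon$.
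\end{proof}

For discrete $H$ we have $iT_x^*X=i\g^*$. So Theorem \ref{thm:bundle}(b), applied at a single point, shows that the Hausdorff distance is finite in this case too, even if $\epsilon(X)=0$.

\begin{proof}[Proof of Corollary \ref{cor:cone}]
Both sides are $G$-invariant, so it suffices to consider a normal element $\lambda\ne0$. If $\lambda\in\overline{\mu(iT^*X)}$, then it lies in the left side by Theorem \ref{thm:main}(c). Conversely, suppose $t_n\xi_n\to\lambda$, with $t_n\downarrow0$, $\xi_n\in\mathcal O_{\sigma_n}$ and $\sigma_n\in\supp L^2(X)$. The orbit $t_n\mathcal O_{\sigma_n}$ is closed, and its normal elements form $t_nK\lambda_{\sigma_n}$. By \eqref{eq:lipschitz}, $\dist(\lambda,t_nK\lambda_{\sigma_n})\to0$. Hence $\lambda\in\AC(\Sigma(X))=\mathcal C(X)$.

To deduce \eqref{eq:HW}, it remains to see that $\sigma\in\widehat G'_{\rm temp}$ whenever all root values of $\lambda_\sigma$ are sufficiently large in modulus. A unitary representation is its own Hermitian dual. So $w(\lambda_\sigma+\nu_r)=\lambda_\sigma-\nu_r$ for some $w$ in the complex Weyl group. By (F3) and Proposition \ref{prop:real}, $|w\lambda_\sigma-\lambda_\sigma|\le2|\nu_r|\le C$. The fixed space of an element $w\ne1$ lies in a root hyperplane, so $w=1$ when the root values are large. Then $\nu_r=0$, and $\sigma$ is tempered with regular infinitesimal character $\lambda_\sigma$.
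\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ds}]
Suppose $\lambda\in\mathcal W$ and $\alpha(\lambda)>2r$ for all positive roots $\alpha$. We claim that the closed ball of radius $r$ about $\lambda$ in $i\g$ lies in $G\mathcal W$. Since $\ad\lambda$ is normal, for $\xi$ in the ball each eigenvalue of $\ad\xi$ is within $r$ of an eigenvalue of $\ad\lambda$. By continuity, exactly $\op{rank}\g$ of them have modulus at most $r$. So the ball consists of regular semisimple elements. As $G\mathcal W$ is open and closed in $(i\g^*)'$, the claim follows.

Assume (ii), with $C'$ large. By Theorem \ref{thm:main}(a) and the claim, $\overline{\mu(iT^*X)}$ meets the open invariant set $G\mathcal W$. This gives (i).

Assume (i), and choose $x\in X$ and $\lambda\in\mathcal W\cap iT_x^*X$. Apply the proof of Theorem \ref{thm:bundle}(b) to $t\lambda$, with $\xi=t\lambda$. The open set \eqref{eq:open} meets the support, so it has positive Plancherel measure. For each of its members, $K\lambda_\sigma$ passes within $C/\epsilon(x)$ of $t\lambda$. When $t$ is large, the claim shows that $K\lambda_\sigma$ meets $\mathcal W$, at a distance from the walls which tends to infinity with $t$. The centralizer $\mf t_1+\mf a_1$ of $\lambda_\sigma$ is then compact, so $\mf a_1=0$ and $\sigma$ is in the discrete series. The set \eqref{eq:open} is therefore countable, and it contains an atom of the Plancherel measure. This gives (iii). Clearly (iii) implies (ii).
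\end{proof}

\begin{example}
Consider the spaces
\[X=\op{Sp}(2n,\R)/[\op{Sp}(2l,\mathbb Z)\times\op{Sp}(2m,\R)],\qquad l+m\le n,\]
of \cite{HW17}. Identify $i\g^*$ with the real quadratic forms on $\R^{2n}$. The annihilator of $\mf h$ consists of the forms vanishing on a symplectic subspace of dimension $2m$. A regular element of $i\mf t^*$ with $p$ positive coordinates corresponds to a form of signature $(2p,2n-2p)$. Such a form has an isotropic subspace of dimension $2m$ only if $m\le p\le n-m$.

By Corollary \ref{cor:ds}, every Harish-Chandra discrete series representation in $L^2(X)$ with $p<m$ or $p>n-m$ has its parameter within distance $C'$ of a wall, where $C'$ depends only on $n$. For $m\ge1$ this applies to all holomorphic discrete series. Formula \eqref{eq:HW} shows only that finitely many such parameters lie in each closed cone of regular elements. When $2m>n$, our conclusion also follows from \cite[Theorem 1.5]{HO24}. When $2m\le n$, that theorem does not distinguish between the chambers, because they have the same infinitesimal characters.
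\end{example}

\section{Sharpness and Whittaker Models}\label{sec:sharp}

The constant in Theorem \ref{thm:main}(a) cannot be zero. If $G$ is compact, connected and nonabelian and $X$ is a point, then $\mathcal C(X)=\{0\}$ and $\Sigma(X)=K\rho$. The factor $\epsilon(X)^{-1}$ in part (b) cannot be improved either. If $G$ is the circle group and $H$ is its subgroup of order $m$, then $\mathcal C(X)$ is the whole line, $\Sigma(X)$ is a lattice of spacing comparable to $m$, and $\epsilon(X)$ is comparable to $1/m$.

Finally, the twist in Theorem \ref{thm:bundle} is necessary. Let $G=\op{SL}(2,\R)$, let $N$ be the upper triangular unipotent subgroup, and let $\chi$ be a nontrivial unitary character of $N$. It was observed in \cite[Section 8]{HW17} that the wave front set of $\Ind_N^G\chi$ contains half of the elliptic cone, although $\mu(iT^*(G/N))$ has no nonzero elliptic element. Identify $i\g^*$ with $\mf{sl}(2,\R)$. At the base point, $\mathcal Y_x$ is the affine plane of matrices whose lower left entry is a fixed nonzero number. This plane meets every hyperbolic orbit. It meets a nonzero elliptic orbit exactly when the lower left entries on that orbit have the same sign as the fixed number. So $\mathcal C(G/N,\chi)$ consists of the normal hyperbolic elements together with one closed elliptic half line. Theorem \ref{thm:bundle} places $\Sigma(\Ind_N^G\chi)$ at bounded Hausdorff distance from this set, uniformly in $\chi$. This agrees with the Whittaker Plancherel formula, in which the principal series and one of the two families of discrete series occur.

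\end{document}
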